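\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem*{theoA}{Theorem A}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Unbounded orbits of the half-wave equation]{Construction of solutions with unbounded Sobolev norms for the defocusing cubic half-wave equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a smooth global solution of the defocusing cubic half-wave equation on the circle whose $H^s$ norm grows like $(t^2\log t)^{s-1/2}$, for every $s>\frac12$. This answers the question of the existence of unbounded Sobolev trajectories for this equation. We also construct $H^1$ solutions of any positive mass whose $H^1$ norm grows exponentially. These solutions consist of a plane wave and of a concentrating bubble which travels in the opposite direction. They are obtained by a compactness argument, from estimates which are uniform with respect to a final time tending to infinity.
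\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the defocusing cubic half-wave equation on $\T=\R/2\pi\mathbb Z$,
\begin{equation}\tag{HW}\label{HW}
i\partial_tu-|D|u=|u|^2u,\qquad (t,x)\in\R\times\T,
\end{equation}
where $u$ is complex-valued, $D=-i\partial_x$ and $|D|e^{inx}=|n|e^{inx}$. The Cauchy problem was solved by P.\,G\'erard and S.\,Grellier.

\begin{theoA}[\cite{GG12}]
For every $u_0\in H^{1/2}(\T)$, equation \eqref{HW} has a unique solution $u\in C(\R,H^{1/2})$ with $u(0)=u_0$. If $u_0\in H^s$ for some $s>\frac12$, then $u\in C(\R,H^s)$.
\end{theoA}

The flow preserves the mass, the momentum and the energy,
\[
\int|u|^2,\qquad \int Du\,\bar u,\qquad \int |D|u\,\bar u+\frac12\int|u|^4,
\]
where integrals are taken with respect to $dx/2\pi$. Thus every solution is bounded in $H^{1/2}$. The conservation laws do not control the $H^s$ norms for $s>\frac12$, whose growth expresses a transfer of energy to high frequencies. Does \eqref{HW} have a smooth solution which is unbounded in $H^s$? This is the half-wave version of a question of J.\,Bourgain \cite{Bo00} on the Schr\"odinger equation on tori. Our main result gives a positive answer.

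\begin{theo}\label{th1}
There exists a solution $u\in C^\infty(\R\times\T)$ of \eqref{HW} such that, for every $s>\frac12$,
\[
\|u(t)\|_{H^s}^2\sim 2\,\Gamma(2s+1)\,\big(16\,t^2\log t\big)^{2s-1}\qquad\text{as } t\to+\infty .
\]
More precisely, there are real functions $\vartheta(t)$, $x(t)$, $r(t)\sim(16t^2\log t)^{-1}$ and a complex function $B(t)\to-\sqrt2$ such that, for every $s\ge0$ and for large $t$,
\begin{equation}\label{shape}
u(t,x)=e^{-i(x+\vartheta(t))}\Big(\sqrt8+\frac{r(t)B(t)\,e^{i(x-x(t))}}{1-\sqrt{1-r(t)}\,e^{i(x-x(t))}}\Big)+O_{H^s}\big(r(t)^{1-s}\big).
\end{equation}
\end{theo}

\begin{rem}
This solution has energy $42$. Up to a phase, it converges in $L^2$ to the plane wave $\sqrt8e^{-ix}$, which has energy $40$. The difference escapes to infinite frequency.
\end{rem}

\begin{rem}
The solutions of this paper are not small in $H^{1/2}$, and we make no claim about generic data.
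\end{rem}

To our knowledge, the earlier results on the half-wave equation give only a finite amplification. In \cite{GG12}, P.\,G\'erard and S.\,Grellier compared small solutions of \eqref{HW} with those of the cubic Szeg\H o equation \cite{GG10}, on a long but finite time interval. They obtained solutions whose $H^s$ norm is multiplied by an arbitrarily large factor. O.\,Pocovnicu \cite{Po13} proved a related result on the line. For the focusing equation on the line, P.\,G\'erard, E.\,Lenzmann, O.\,Pocovnicu and P.\,Rapha\"el \cite{GLPR} constructed two-solitons whose $H^1$ norm grows during a transient regime and then saturates.

Unbounded orbits are known for the Szeg\H o equation, which is completely integrable; see \cite{Po11} for the line and \cite{GG17} for the circle. The closest work to ours is that of H.\,Xu \cite{Xu14}. She added to the Szeg\H o equation a linear term acting on the zero mode, and found rational solutions of this integrable model with exponential growth. Our starting point is that her model is the nonnegative frequency part of \eqref{HW}, once the Fourier modes are shifted by one. The exponential regime persists for the full equation, at the level of $H^1$ solutions.

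\begin{theo}\label{th2}
Let $a>0$ and $0<\gamma\le2\sqrt2\,a$. There exist $\beta>0$ and a solution $u\in C(\R,H^1)$ of \eqref{HW}, of mass $a^2$, such that for $\frac12<s\le1$,
\[
\|u(t)\|_{H^s}^2\sim\beta^2\,\Gamma(2s+1)\,e^{(2s-1)\gamma t}\qquad\text{as } t\to+\infty .
\]
\end{theo}

Theorem \ref{th2} should be compared with the upper bound $Ce^{Ct^2}$ proved by J.\,Thirouin \cite{Th17}. For the cubic Schr\"odinger equation, finite amplification on $\T^2$ is proved in \cite{CKSTT,GK15}. Unbounded orbits were obtained for modified nonlinearities in \cite{Ha14} and on $\R\times\T^d$, $d\ge2$, in \cite{HPTV}. Here the domain is compact and the equation is not modified.

\medskip
\noindent\textbf{Sketch of the proof of Theorem \ref{th1}.}
We follow the scheme used by O.\,Landoulsi \cite{La19} to construct solitary waves outside an obstacle, which goes back to F.\,Merle \cite{Me90}; see also \cite{MM06,CMM11}. One transplants an explicit solution of a model problem into the true equation, so that the defect decays for large time. One then solves the equation backward from times $T_n\to\infty$. The difference is estimated by a quadratic form, up to finitely many directions which obey differential equations, and one concludes by compactness. Three points are specific to our problem.

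First, the model solution is a bubble of height $O(1)$ and width $r$ on a plane wave (\S\ref{s21}). It concentrates at a rate proportional to $\sin\varphi$, where $\varphi$ is a relative phase. The defect has negative frequencies only. Correcting it lowers the Hamiltonian, which reduces to about
\[
8r\varphi^2-4r^2\log(1/r).
\]
The zero level of this function contains a curve along which $r\to0$ in infinite time. Concentration driven by a weak interaction appears, for another equation, in the work of Y.\,Martel and P.\,Rapha\"el \cite{MR18}.

Second, in order to obtain a smooth solution, we use a defect which decays faster than any power of $t$. The motion is slow, and we can correct the family of profiles so that it is invariant to all orders (\S\ref{s22}, \S\ref{s23}). This is the classical idea of a formal slow manifold. High order approximations are used to absorb the losses of a linear estimate in \cite{Gr00,MRT}.

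Third, the linearized energy is indefinite. We replace it by a corrected $L^2$ norm. The bubble being rational, the main term in the derivative of this norm has finite rank. This gives the uniform estimates in Section \ref{s3}. Unlike in \cite{La19,CMM11}, no topological argument is needed.

\medskip
\noindent\textbf{Sketch of the proof of Theorem \ref{th2}.}
In Section \ref{s4} the phase $\varphi$ is locked at a value in $(0,\pi)$ and $r=e^{-\gamma t}$. After one correction, the defect decays faster than the linearized flow grows backward in time, and the same compactness argument applies.

Appendix \ref{appA} contains the inversion of the linearized operator, and Appendix \ref{appB} the expansion of the conserved quantities.

\medskip
\noindent\textbf{Notation.}
We write $\ip fg=\int f\bar g$, $\|\cdot\|$ for the $L^2$ norm, $w_n$ for the Fourier coefficients of $w$, and $\|w\|_{H^s}^2=\sum\langle n\rangle^{2s}|w_n|^2$ with $\langle n\rangle^2=1+n^2$. We split $w=w_++w_-\in L^2_+\oplus L^2_-$ according to the frequencies $n\ge0$ and $n<0$. A quantity is $O(t^{-\infty})$ if it is $O(t^{-N})$ for every $N$, and similarly for $O(r^\infty)$. Finally, $\Lambda=\log(1/r)$.

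\section{Construction of the solution from uniform estimates}

We set $u(t,x)=e^{-i(x-t)}f(t,x-t)$ and denote by $y$ the space variable of $f$. Then \eqref{HW} is equivalent to
\begin{equation}\label{eqf}
i\partial_tf=Kf+|f|^2f,\qquad K=|D-1|-(D-1).
\end{equation}
The symbol of $K$ equals $0$ for $n\ge1$ and $2+2|n|$ for $n\le0$. In particular $K^{-1}$ maps $L^2_-$ into $H^1\subset L^\infty$. Equation \eqref{eqf} preserves
\[
M(f)=\|f\|^2,\qquad P(f)=\ip{Df}f,\qquad H(f)=\ip{(K-2)f}f+\frac12\int(|f|^2-8)^2 .
\]

\subsection{Properties of the rational profiles}\label{s21}
Our parameters are $\theta=(\alpha,\eta,a,\beta,\varphi,r)\in\R^6$, where $(a,\beta)$ stays in a compact subset of $(0,\infty)^2$ and $r>0$ is small. We put
\[
p=\sqrt{1-r},\quad z=e^{i(y-\eta)},\quad h=\frac z{1-pz},\quad B=-\beta e^{-i\varphi},\quad g=e^{-i\alpha}(a+rBh).
\]
Direct computations give
\begin{equation}\label{idh}
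\begin{gathered}
z^{-1}h=1+ph,\qquad pzh=h-z,\qquad r|h|^2=1+ph+p\bar h,\\
Dh=h+ph^2,\qquad \partial_rh=-\frac{h^2}{2p},\qquad |rh|\le2,\qquad \|rh\|^2=r,\qquad \|rh\|_{L^4}^4=r(1+p^2).
\end{gathered}
\end{equation}
Hence the derivatives of $rh$ with respect to $r\partial_y$ and $r\partial_r$ are polynomials in $rh$, without constant term and with bounded coefficients. Since $h=\sum_{n\ge1}p^{n-1}z^n$, we also have
\begin{equation}\label{Hsh}
\|rh\|_{H^s}^2\sim\Gamma(2s+1)\,r^{1-2s}\qquad (r\to0,\ s\ge0).
\end{equation}

Let $\cT$ be the complex span of $1,h,h^2$, and $\Pi$ the orthogonal projection on $\cT$. The Blaschke factor $\Theta=rh-p=\frac{z-p}{1-pz}$ has modulus one, and $L^2_+\ominus\Theta L^2_+$ is spanned by the unit vector $r^{1/2}/(1-pz)$. Therefore $e_0=1$, $e_1=r^{1/2}h$, $e_2=\Theta e_1$ is an orthonormal basis of $\cT$, and
\begin{equation}\label{Tperp}
\cT^\perp=L^2_-\oplus z\Theta^2L^2_+ .
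\end{equation}

Vector fields in the variable $\theta$ are real and act as derivations. We use the frame
\[
\zeta_1=\partial_\alpha,\quad\zeta_2=\partial_a,\quad\zeta_3=r^{-1/2}\partial_\beta,\quad\zeta_4=r^{-1/2}\partial_\varphi,\quad\zeta_5=r^{1/2}\partial_r,\quad\zeta_6=r^{1/2}\partial_\eta .
\]
The vectors $\zeta_jg$ belong to $\cT$. Up to errors $O(r^{1/2})$ and the factor $e^{-i\alpha}$, they are equal to
\begin{equation}\label{basis}
-ia,\quad 1,\quad \beta^{-1}Be_1,\quad -iBe_1,\quad \tfrac12B(e_1-e_2),\quad -iB(e_1+e_2).
\end{equation}
So they form a real basis of $\cT$, uniformly for small $r$, and
\begin{equation}\label{Pi}
\|\Pi w\|\lesssim\sum_j|\im\ip w{\zeta_jg}| .
\end{equation}

The vector field $X_0$ below is the finite dimensional system of \cite{GG10,Xu14}, written in our coordinates.

\begin{lem}\label{lemX0}
There is a vector field $X_0$, with coefficients independent of $(\alpha,\eta)$, such that
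\begin{equation}\label{eqg}
Kg+|g|^2g-iX_0g=R:=e^{-i\alpha}\,r\bar B(a+pB)^2\,\bar h .
\end{equation}
Its components are
\begin{equation}\label{X0}
\begin{aligned}
X_0^\alpha&=2+a^2+O(r),& X_0^a&=O(r),& X_0^\varphi&=|a+B|^2-2+O(r),\\
X_0^\eta&=r\big(\beta^2-p^{-1}a\beta\cos\varphi\big),& X_0^\beta&=0,& X_0^r&=-2rp\,a\beta\sin\varphi,
\end{aligned}
\end{equation}
where each $O(r)$ is the product of $r$ and a function which is smooth up to $r=0$.
\end{lem}

\begin{proof}
By symmetry we may take $\alpha=\eta=0$. By \eqref{idh}, $r^2h|h|^2=p+h+rph^2+p^2\bar h$. Expanding the cubic term, we get
\[
Kg+|g|^2g=(2+a^2)a+r\beta^2(2a+pB)+(2a^2+2ap\bar B+\beta^2)\,rBh+r(aB+p\beta^2)\,rBh^2+R .
\]
For any vector field $X$,
\[
iXg=aX^\alpha+iX^a+\Big(X^\alpha+X^\eta+X^\varphi+\frac{iX^\beta}\beta+\frac{iX^r}r\Big)rBh+\Big(pX^\eta-\frac{iX^r}{2p}\Big)rBh^2 .
\]
It remains to identify the coefficients of $1$, $h^2$ and $h$, in this order.
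\end{proof}

The first correction of the profile is
\begin{equation}\label{W1}
W^{\rm I}=-K^{-1}R=-e^{-i\alpha}\,r\bar B(a+pB)^2\sum_{n\ge1}\frac{p^{n-1}}{2n+2}\,z^{-n}.
\end{equation}

\subsection{The linearized operator}\label{s22}
For $a=\sqrt8$, $\beta=\sqrt2$, $\varphi=0$, the field $X_0$ is at leading order the generator $10\,\partial_\alpha-2r\partial_\eta$ of a symmetry. Until the end of this section we work near these values, in the region
\[
0<r<r_0,\qquad|\varphi|<r^{1/6},\qquad|a-\sqrt8|<r^{1/3},\qquad|\beta-\sqrt2|<r^{1/3},
\]
with $r_0$ small. Let $\mathcal V=\{r\partial_r,\ r^{1/6}\partial_\varphi,\ r^{1/3}\partial_a,\ r^{1/3}\partial_\beta\}$. For $m\in\R$, we denote by $s^m$ the class of smooth scalar functions $c$ of $\mu=(a,\beta,\varphi,r)$, and by $S^m$ the class of smooth functions $W$ of $(\mu,y)$, such that
\[
|V_1\cdots V_jc|\lesssim_j r^m,\qquad\|(r\partial_y)^kV_1\cdots V_jW\|\lesssim_{j,k}r^m
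\]
for all $j,k\ge0$ and $V_i\in\mathcal V$. The smaller classes $s^m_\flat$ and $S^m_\flat$ are defined in the same way, with $\mathcal V$ replaced by $\{r\partial_r,\partial_\varphi,\partial_a,\partial_\beta\}$. Computations in these classes are made at $\alpha=\eta=0$. Profiles are extended to all $\theta$ by the formula $e^{-i\alpha}W(\mu,y-\eta)$, so that $i\partial_\alpha W=W$ and $i\partial_\eta W=DW$.

Since $\|W\|_{L^\infty}\lesssim r^{-1/2}(\|W\|+\|r\partial_yW\|)$, we have $S^mS^{m'}\subset S^{m+m'-1/2}$. Multiplication by $rh$ or $r\bar h$ preserves $S^m$. The same holds for $S^m_\flat$. Moreover
\begin{equation}\label{zetaS}
e_j,\ \zeta_jg\in S^0_\flat,\qquad W^{\rm I}\in S^1_\flat,\qquad\zeta_jS^m\subset S^{m-5/6},\qquad\zeta_jS_\flat^m\subset S_\flat^{m-1/2}.
\end{equation}
For $W^{\rm I}$ we have used that $(rn)^k(r\partial_r)^jp^{n-1}$ is bounded.

Let $g_*=\sqrt8-\sqrt2\,rh$. The linearized operator is the real-linear operator
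\[
LW=(K-10+2rD)W+2|g_*|^2W+g_*^2\,\overline W .
\]
It depends on $r$ only.

\begin{lem}[Invertibility]\label{lemL}
Let $r_0$ be small enough. For every $\Phi\in S^m$ there exist $W\perp\cT$ and $\tau\in\cT$ such that $LW=\Phi+\tau$ and $W,KW,\tau\in S^m$. If in addition $\Phi\in S^1_\flat$, then $W,KW,\tau\in S^1_\flat$.
\end{lem}

\begin{proof}
See Appendix \ref{appA}.
\end{proof}

\subsection{The approximate solution}\label{s23}

\begin{prop}\label{propF}
There exist $W^{\rm II}\perp\cT$ with $W^{\rm II},KW^{\rm II}\in S^1$, and real $x_1,\dots,x_6\in s^1$, with the following property. Set
\begin{equation}\label{FX}
W=W^{\rm I}+W^{\rm II},\quad F=g+W,\quad X=X_0+\sum_jx_j\zeta_j,\quad \Psi=KF+|F|^2F-iXF .
\end{equation}
Then $\Psi\in S^m$ for every $m$, and $\|\zeta_jW\|\lesssim r^{1/2}$ for $1\le j\le6$.
\end{prop}

\begin{proof}
\emph{Step 1: two identities.} Let $W^{\rm II},KW^{\rm II}\in S^1$ and $x_j\in s^1$ be arbitrary. By \eqref{eqg} and \eqref{W1},
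\begin{equation}\label{Psi}
\Psi=KW^{\rm II}+\big(|F|^2F-|g|^2g\big)-iXW-i\sum_jx_j\zeta_jg .
\end{equation}
By \eqref{X0}, the functions $X_0^\alpha-10$, $r^{-1}X_0^\eta+2$ and $X_0^\varphi$ are in $s^{1/3}$, while $X_0^a\in s^1$ and $r^{-1}X_0^r\in s^{1/6}$. Together with \eqref{zetaS}, this gives
\begin{equation}\label{slow}
iXU-(10-2rD)U\in S^{m+1/6}\qquad\text{for all }U\in S^m .
\end{equation}
It also follows from \eqref{Psi} that $\Psi\in S^1_\flat$ whenever $W^{\rm II},KW^{\rm II}\in S^1_\flat$ and $x_j\in s^1_\flat$.

\emph{Step 2: iteration.} We start from $W^{\rm II}=0$, $x_j=0$ and $m=1$. Assume that $W^{\rm II},KW^{\rm II}\in S^1_\flat$, $x_j\in s^1_\flat$, and $\Psi\in S^m$ with $m\ge1$. Lemma \ref{lemL} gives $U\perp\cT$ and $\tau\in\cT$ such that
\[
LU=-\Psi+\tau,\qquad U,KU,\tau\in S^m\cap S^1_\flat .
\]
By \eqref{basis} and \eqref{zetaS}, we can write $\tau=i\sum\tilde x_j\zeta_jg$ with real $\tilde x_j\in s^m\cap s^1_\flat$. We add $U$ to $W^{\rm II}$ and $\tilde x_j$ to $x_j$. Since $\Psi+LU-\tau=0$, the new defect is
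\begin{align*}
&\big[|F+U|^2(F+U)-|F|^2F-2|g_*|^2U-g_*^2\overline U\big]\\
&\qquad-\big[iXU-(10-2rD)U\big]-i\sum_j\tilde x_j\zeta_j(W+U).
\end{align*}
Each of these three terms is in $S^{m+1/6}$. For the first one, $g-g_*$ is a combination of $1$ and $rh$ with coefficients in $s^{1/6}$, and $S^1S^m\subset S^{m+1/2}$. For the second one we use \eqref{slow}. For the third one, $\zeta_j(W+U)\in S^{1/6}$.

\emph{Step 3: summation.} We have obtained corrections $(U^{(l)},KU^{(l)},\tilde x^{(l)})$ of order $m_l=1+l/6$, for $l\ge0$. We sum them by Borel's method. Let $\chi$ be a cut-off function equal to $1$ near $0$. We multiply the $l$-th correction by $\chi(r/r_l)$, with $r_l$ so small that the first $l$ seminorms of order $m_l-\frac16$ of the product are at most $2^{-l}$. For every $J$, the sum of the series differs from the sum of the first $J$ corrections by a term of order $m_J$. By \eqref{Psi}, such a term changes $\Psi$ by an element of $S^{m_J}$. Hence $\Psi\in S^{m_J}$ for all $J$. Taking $J=2$, we see that $W\in S^1_\flat+S^{4/3}$, and \eqref{zetaS} gives $\|\zeta_jW\|\lesssim r^{1/2}$.
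\end{proof}

We now select a trajectory by means of the conservation laws. Put
\[
I=(I_1,I_2,I_3)=\big(M(F),P(F),H(F)\big),
\]
which is a function of $\mu$. At any smooth $f$, the differentials of $M,P,H$ vanish on $-i(Kf+|f|^2f)$. Since $XF=-i(KF+|F|^2F)+i\Psi$, we obtain
\begin{equation}\label{XI}
XI=O(r^\infty),\quad\text{together with all its derivatives.}
\end{equation}

\begin{lem}\label{lemI}
We have $I_1-a^2\in s^1$, $I_2-\beta^2\in s^1$ and, modulo $s^2$,
\[
I_3=\tfrac12(a^2-8)^2+r\beta^2\big(|a+B|^2+a^2-10\big)-\tfrac12\beta^2|a+B|^4\,r^2\Lambda .
\]
\end{lem}

\begin{proof}
See Appendix \ref{appB}.
\end{proof}

\begin{prop}\label{propG}
There is a smooth path $\theta(t)$, defined for large $t$, such that
\[
\theta'=X(\theta)+O(t^{-\infty}),\qquad r(t)\sim\frac1{16\,t^2\log t}.
\]
Along this path $|X^r|\ge r^{3/2}$, and the matrix $\partial I/\partial(a,\beta,\varphi)$ is bounded, with inverse $O(r^{-3/2})$.
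\end{prop}

\begin{proof}
We solve $I=(8,2,0)$. The derivatives in $(a,\beta)$ of an element of $s^1$ are $O(r^{2/3})$. By the contraction principle, the first two equations therefore determine $a$ and $\beta$ as smooth functions of $(\varphi,r)$, with
\[
|a-\sqrt8|+|\beta-\sqrt2|\lesssim r,\qquad|\partial_\varphi a|+|\partial_\varphi\beta|\lesssim r^{5/6}.
\]
As $|a+B|^2=a^2+\beta^2-2a\beta\cos\varphi$, the function $I_3$ becomes
\[
\mathcal H(\varphi,r)=16r(1-\cos\varphi)-4(5-4\cos\varphi)^2r^2\Lambda+O(r^2),
\]
and the $\varphi$-derivative of the remainder is $O(r^{11/6})$. On the interval $\frac12\sqrt{r\Lambda}\le\varphi\le\sqrt{r\Lambda}$, we have $\mathcal H=8r\varphi^2-4r^2\Lambda+O(r^2)$ and $\partial_\varphi\mathcal H\ge r^{3/2}$. So $\mathcal H$ has exactly one zero there, and it satisfies
\[
\varphi^2=\tfrac12r\Lambda+O(r).
\]
This defines a smooth curve $\mu_*(r)$ on which $I$ is constant. The matrix $\partial I/\partial(a,\beta,\varphi)$ is bounded. Its determinant is the product of $\partial_\varphi\mathcal H$ and $\det\partial(I_1,I_2)/\partial(a,\beta)=16+o(1)$, whence the bound on the inverse.

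Let $X^\mu$ be the $\mu$-part of $X$. On the curve, the vector $X^\mu-X^r\frac{d\mu_*}{dr}$ has no $r$-component, and its image by $dI$ is $O(r^\infty)$ by \eqref{XI}. Hence this vector is $O(r^\infty)$. We define $\theta(t)$ by $\mu=\mu_*(r)$ and $r'=X^r$, $\alpha'=X^\alpha$, $\eta'=X^\eta$. By \eqref{X0},
\[
X^r=-2rp\,a\beta\sin\varphi+O(r^{3/2})=-4\sqrt2\,r^{3/2}\Lambda^{1/2}\big(1+O(\Lambda^{-1/2})\big).
\]
Thus $r$ decreases to $0$ in infinite time, and $\frac d{dt}(r\Lambda)^{-1/2}\to2\sqrt2$. This gives $r\Lambda\sim(8t^2)^{-1}$ and $\Lambda\sim2\log t$, and the proposition follows.
\end{proof}

The approximate solution is $G(t)=F(\theta(t))$. For large $t$ we have $t^{-3}\le r\le t^{-2}$. By Propositions \ref{propF} and \ref{propG}, for every $k$,
\begin{equation}\label{boundsG}
\|\partial_y^kG\|_{L^\infty}\lesssim r^{-k},\qquad\cE:=KG+|G|^2G-i\partial_tG=O_{H^k}(t^{-\infty}).
\end{equation}

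\subsection{Compactness argument}\label{s24}
Fix a sequence $T_n\to+\infty$. Let $f^n$ be the solution of \eqref{eqf} with $f^n(T_n)=G(T_n)$. It is smooth and global by Theorem A.

\begin{prop}[Uniform estimates]\label{mainprop}
For all integers $k,N\ge1$ there exists $T_*=T_*(k,N)$, independent of $n$, such that
\[
\|f^n(t)-G(t)\|_{H^k}\le t^{-N}\qquad\text{for } T_*\le t\le T_n .
\]
\end{prop}

The proof is given in Section \ref{s3}.

\begin{proof}[Proof of Theorem \ref{th1} assuming Proposition \ref{mainprop}]
On compact subintervals of $[T_*(2,1),\infty)$, the sequence $f^n$ is bounded in $H^2$, and $\partial_tf^n$ is bounded in $H^1$. By Ascoli's theorem, a subsequence converges in $H^1$, locally uniformly in time, to a solution $f$ of \eqref{eqf}. By weak lower semicontinuity, $\|f(t)-G(t)\|_{H^k}=O(t^{-\infty})$ for every $k$. Theorem A shows that $f$ extends to $\R$ and belongs to $C(\R,H^k)$ for every $k$. By the equation, it is smooth.

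Since $W\in S^1$, we have $\|f-g\|_{H^s}\lesssim r^{1-s}$ for $s\ge0$. This is \eqref{shape}, with $\vartheta=\alpha-t$ and $x(t)=t+\eta$. The asymptotics of the Sobolev norms follow from \eqref{Hsh} and $\beta^2\to2$.
\end{proof}

\section{Proof of the uniform estimates}\label{s3}

We drop the index $n$, except in $T_n$. The difference $w=f^n-G$ vanishes at $T_n$ and solves
\begin{equation}\label{lin}
i\partial_tw=\cL_tw+S,\qquad\cL_tw=Kw+2|G|^2w+G^2\bar w,
\end{equation}
with
\begin{equation}\label{source}
S=\cE+\bar Gw^2+2G|w|^2+|w|^2w .
\end{equation}
The operator $\cL_t$ is symmetric for $\re\ip\cdot\cdot$. Hence, for any smooth $Y(t,y)$,
\begin{equation}\label{sympl}
\frac d{dt}\im\ip wY=\im\ip w{\partial_tY+i\cL_tY}-\re\ip SY .
\end{equation}

\subsection{Bootstrap argument}
We use two lemmas on the linear equation \eqref{lin}. The first one is stated for a general path, since it is used again in Section \ref{s4}.

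\begin{lem}[Control of the $L^2$ norm]\label{lemq}
Let $\theta(t)$ be a $C^1$ path of parameters as in \S\ref{s21}, with $r$ small enough. Let $G=g+Z$, where $Z$ is continuous with values in $H^1$, and assume
\begin{equation}\label{hyp}
|\alpha'-2-a^2|+|a'|+|\eta'|+|r'|+\|Z\|\lesssim r,\qquad|\beta'|+|\varphi'|\lesssim1,\qquad\|Z\|_{L^\infty}\lesssim r^{1/2}.
\end{equation}
Put $b=ae^{-i\alpha}$ and $\rho(w)=\bar bw_1+b\,\overline{w_{-1}}$. There exist a quadratic form $q$ and a real-linear functional $\tilde\rho$, both depending on $t$, such that
\[
\|w\|^2\lesssim q(w)\lesssim\|w\|^2,\qquad|\tilde\rho(w)-\rho(w)|\lesssim r\|w\|,
\]
and such that, if $w$ and $S$ are continuous with values in $L^2$ and satisfy \eqref{lin}, then
\begin{align}
\Big|\frac d{dt}q(w)\Big|&\lesssim\|w\|\big(r^{1/2}\|w\|+\|\Pi w\|+|\rho(w)|+\|S\|\big),\label{dq}\\
\Big|\frac d{dt}\tilde\rho(w)-2i\tilde\rho(w)\Big|&\lesssim r\|w\|+r^{1/2}\|\Pi w\|+\|S\|.\label{drho}
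\end{align}
\end{lem}

The approximate solution of \S\ref{s23} satisfies \eqref{hyp} with $Z=W$, by \eqref{X0} and \eqref{FX}.

\begin{lem}[Control of the tangent directions]\label{lemtan}
Let $G$ be as in \S\ref{s23}. There exist $C_0$ and a time $T^0$ with the following property. Let $\nu>C_0$, and let $w$ solve \eqref{lin} on $[T,T_n]$, $T\ge T^0$, with $w(T_n)=0$, $\|w\|\le1$ and $\|S\|\le t^{-\nu}$. Then
\[
\|\Pi w\|\le C_0r^{1/2}\|w\|+C_\nu t^{C_0-\nu}\qquad\text{on }[T,T_n],
\]
where $C_\nu$ depends only on $\nu$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{mainprop}]
Fix $k\ge1$ and set
\[
\cN(t)^2=t^2|\tilde\rho(w)|^2+\sum_{j=0}^kt^{-8j}q(\partial_y^jw).
\]
Then $\|w\|_{H^k}\lesssim t^{4k}\cN$ and $|\rho(w)|\lesssim t^{-1}\cN$. It suffices to prove that, for every large $N$, one has $\cN\le t^{-N}$ on $[T_*,T_n]$, with $T_*$ independent of $n$. Assume that this bound holds on $[T,T_n]$, where $T\ge T_*$. Below, $C_k$ denotes constants which do not depend on $N$.

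By \eqref{boundsG} and \eqref{source}, $\|S\|_{H^k}\le t^{11k+1-2N}$ if $N\ge4k$ and $T_*$ is large. For large $N$, Lemma \ref{lemtan} then gives
\[
\|\Pi w\|\le C_0r^{1/2}\|w\|+C_{k,N}t^{C_k-2N}.
\]
We insert this in \eqref{dq} and \eqref{drho} and use $r\le t^{-2}$. The derivatives of $q(w)$ and of $t^2|\tilde\rho(w)|^2$ are then bounded by
\begin{equation}\label{boot}
C_kt^{-1}\cN^2+C_{k,N}t^{C_k-2N}\cN .
\end{equation}

For $1\le j\le k$, the function $\partial_y^jw$ solves \eqref{lin} with a source $S_j$, which is the sum of $\partial_y^jS$ and of commutator terms. By \eqref{boundsG} and $\|\partial_y^je_i\|\lesssim r^{-j}$,
\[
\|S_j\|+\|\Pi\partial_y^jw\|+|\rho(\partial_y^jw)|\lesssim\|S\|_{H^k}+\sum_{i<j}r^{i-j}\|\partial_y^iw\|\lesssim\|S\|_{H^k}+t^{4j-1}\cN,
\]
where we used $r^{-1}\le t^3$. By \eqref{dq}, the derivative of $t^{-8j}q(\partial_y^jw)$ is also bounded by \eqref{boot}.

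Integrating on $[t,T_n]$, we obtain
\[
\cN(t)^2\le\frac{C_k}{2N}\,t^{-2N}+C_{k,N}\,t^{C_k+1-3N}\le\frac12t^{-2N},
\]
provided $N\ge2C_k+2$ and $T_*$ is large, depending on $k$ and $N$ only. This improves the assumption. As $\cN(T_n)=0$, we conclude by continuity.
\end{proof}

\subsection{Estimate on the tangent directions}

\begin{proof}[Proof of Lemma \ref{lemtan}]
In this proof the exponents $C$ do not depend on $\nu$. For a vector field $\xi$, set $\ell(\xi)=\im\ip w{\xi F}$, evaluated at $\theta(t)$. Suppose that the coefficients of $\xi$ and their first derivatives are $O(t^C)$ along the path. Applying $\xi$ to the identity $iXF=KF+|F|^2F-\Psi$, and using $\theta'=X+O(t^{-\infty})$, we find
\[
\partial_t(\xi F)+i\cL_t(\xi F)=[X,\xi]F+O_{L^2}(t^{-\infty}).
\]
By \eqref{sympl},
\begin{equation}\label{dl}
\frac d{dt}\ell(\xi)=\ell([X,\xi])+O(t^{C-\nu}).
\end{equation}

Take $\xi_1=\partial_\alpha$, $\xi_2=\partial_\eta$ and $\xi_3=X$. Near the path, let $\xi_4,\xi_5,\xi_6$ be the combinations of $\partial_a,\partial_\beta,\partial_\varphi$ such that $\xi_{3+i}I_k=\delta_{ik}$. By Proposition \ref{propG}, these six fields form a frame. The frame, its first derivatives and the dual frame are $O(t^C)$ along the path.

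For $j\le3$ we have $[X,\xi_j]=0$. Integrating \eqref{dl} from $T_n$ gives $\ell(\xi_j)=O(t^{C-\nu})$.

For $j\ge4$, write $[X,\xi_j]=\sum_ic_i\xi_i$ with $c_i=O(t^C)$. Applying both sides to $I_k$, we get
\[
c_{3+k}=-\xi_j(XI_k)-c_3XI_k=O(t^{-\infty}),
\]
by \eqref{XI}. The case $j\le3$ now shows that $\ell([X,\xi_j])=O(t^{C-\nu})$. A second integration gives $\ell(\xi_j)=O(t^{C-\nu})$.

Consequently $\ell(\zeta_j)=O(t^{C-\nu})$ for all $j$. Since $\|\zeta_jF-\zeta_jg\|\lesssim r^{1/2}$ by Proposition \ref{propF}, the lemma follows from \eqref{Pi}.
\end{proof}

\subsection{Estimate on the $L^2$ norm}\label{s33}

\begin{proof}[Proof of Lemma \ref{lemq}]
We call a term \emph{admissible} if it is bounded by a constant times the right-hand side of \eqref{dq}. Let $V=g^2-b^2$. It is a combination of $rh$ and $(rh)^2$. By \eqref{idh} and \eqref{hyp},
\[
V\in\cT,\qquad\|V\|_{L^\infty}\lesssim1,\qquad\|V\|+\|\partial_tV\|\lesssim r^{1/2}.
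\]
Since $K+2|G|^2$ is self-adjoint and $\|Z\|_{L^\infty}\lesssim r^{1/2}$,
\begin{equation}\label{dmass}
\frac d{dt}\|w\|^2=2\im\int V\bar w^2+2\im\int b^2\bar w^2+\text{admissible terms}.
\end{equation}

\emph{Step 1: the bubble.} The function $V\overline{w_-}^2$ has only positive frequencies, so its integral vanishes. By \eqref{Tperp}, $w_+-\Pi w\in z\Theta^2L^2_+$. Its product with $w_+$ is still orthogonal to $V$. Hence
\[
\Big|\int V\overline{w_+}^2\Big|=\Big|\int V\,\overline{w_+}\,\overline{\Pi w}\Big|\lesssim\|w\|\|\Pi w\| .
\]
To remove the cross term $4\im\int V\overline{w_+}\,\overline{w_-}$, we introduce $Q=\int V\,\overline{w_+}\,\overline{K^{-1}w_-}$, which is $O(r^{1/2}\|w\|^2)$. As $K$ is bounded on $L^2_+$,
\[
\|\partial_tw_+\|+\|\partial_tK^{-1}w_-+iw_-\|_{L^\infty}\lesssim\|w\|+\|S\| .
\]
Therefore $\frac d{dt}\re Q=-\im\int V\overline{w_+}\,\overline{w_-}$, up to admissible terms.

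\emph{Step 2: the plane wave.} Let $Q_m=b^2\,\overline{w_m}\,\overline{w_{-m}}$. The second term of \eqref{dmass} equals $2\im Q_0+4\sum_{m\ge1}\im Q_m$. The terms $m=0$ and $m=1$ are admissible, because $|w_0|\le\|\Pi w\|$ and $\im Q_1=\im(b\,\overline{w_1}\,\rho(w))$. We write the equation as
\begin{equation}\label{modes}
i\partial_tw=(K+2a^2)w+b^2\bar w+\sigma,\qquad\sigma=2(|g|^2-a^2)w+V\bar w+O(|Z||w|)+S .
\end{equation}
Then $|\sigma_m-S_m|\le\|\sigma-S\|_{L^1}\lesssim r^{1/2}\|w\|$. Using $b'=-i(2+a^2)b+O(r)$, we get for $m\ge1$
\[
Q_m'=2i(m-1+a^2)Q_m+ia^4\big(|w_m|^2+|w_{-m}|^2\big)+O\big(r|w_mw_{-m}|+|\sigma_mw_{-m}|+|\sigma_{-m}w_m|\big).
\]
We define
\[
q(w)=\|w\|^2+4\re Q+\sum_{m\ge2}\frac{2\re Q_m}{m-1+a^2}.
\]
The last sum is at most $\frac{a^2}{1+a^2}\|w\|^2$ in absolute value, so $q(w)$ is equivalent to $\|w\|^2$ for small $r$. Since $\sum m^{-2}<\infty$ and $a'=O(r)$, the derivative of this sum is $-4\sum_{m\ge2}\im Q_m$, up to admissible terms. This proves \eqref{dq}.

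\emph{Step 3: the modes $\pm1$.} From \eqref{modes},
\begin{equation}\label{rho1}
\frac d{dt}\rho(w)=2i\rho(w)-i\bar b\sigma_1+ib\,\overline{\sigma_{-1}}+O(r\|w\|).
\end{equation}
By \eqref{idh}, $|g|^2-a^2=r\beta^2+2\re\big((aB+p\beta^2)rh\big)$. So, up to $O(r\|w\|+\|S\|)$, the coefficient $\sigma_{\pm1}$ is a combination of
\[
\ip w{rz^{\pm1}h},\qquad\ip{z^{\mp1}V}w,\qquad r\ip w{z^{\pm1}\bar h}.
\]
By the first two identities of \eqref{idh}, each of $rz^{\pm1}h$ and $z^{\pm1}V$ is the sum of an element of $\cT$ of norm $O(r^{1/2})$ and of a term $O_{L^2}(r)$. The same identities give $z^{\pm1}\bar h=p^{\pm1}\bar h+O_{L^2}(1)$. Hence
\[
\sigma_{\pm1}=\kappa_\pm\ip w{\bar h}+O\big(r\|w\|+r^{1/2}\|\Pi w\|+\|S\|\big),\qquad\kappa_\pm=2r(aB+p\beta^2)p^{\pm1}e^{\mp i\eta},
\]
and $|\kappa_\pm|+|\kappa_\pm'|\lesssim r$. The function $K^{-1}\bar h$ and its time derivative are bounded in $L^2$. Thus $J=\ip w{K^{-1}\bar h}$ satisfies
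\[
|J|\lesssim\|w\|,\qquad J'=-i\ip w{\bar h}+O(\|w\|+\|S\|).
\]
By \eqref{rho1}, the functional $\tilde\rho(w)=\rho(w)-\bar b\kappa_+J-b\,\overline{\kappa_-J}$ satisfies \eqref{drho}.
\end{proof}

\section{Exponential growth}\label{s4}

In this section we prove Theorem \ref{th2}. Since $0<\gamma\le2\sqrt2a$, we can choose $B=-\beta e^{-i\varphi}$ such that
\[
|a+B|^2=2,\qquad2a\im B=2a\beta\sin\varphi=\gamma .
\]
We keep $a,\beta,\varphi$ constant, and for large $t$ we set
\[
\alpha=(2+a^2)t,\qquad r=e^{-\gamma t},\qquad\eta=-\gamma^{-1}(\beta^2-a\beta\cos\varphi)\,r .
\]
By \eqref{X0}, $\theta'-X_0$ is a combination of $\partial_\alpha,\partial_a,\partial_\varphi,r\partial_r,r\partial_\eta$ with coefficients $O(r)$. Therefore
\begin{equation}\label{defect}
Kg+|g|^2g-i\partial_tg=R+c_0(t)+c_1(t)\,rh+c_2(t)(rh)^2,\qquad c_j=O(r).
\end{equation}

\medskip
\noindent\textbf{Step 1: the approximate solution.}
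Consider the equation $i\partial_tw=(K+2a^2)w+b^2\bar w$, which couples only the modes $m$ and $-m$. By \S\ref{s33}, for $m\ge2$ it preserves
\[
|w_m|^2+|w_{-m}|^2+\frac{2\re Q_m}{m-1+a^2}.
\]
Its flow is thus uniformly bounded on these pairs of modes. For $m=0,1$ the flow grows at most linearly, since $\re(\bar bw_0)$ and $|\rho(w)|$ are constant and $\im Q_0$, $\im Q_1$ are bounded by these constants times $C|w_0|$, $C|w_1|$.

We look for a solution $Z=W^{\rm I}+U$ of
\[
i\partial_tZ=(K+2a^2)Z+b^2\bar Z+R+c_0 .
\]
The source term in the equation for $U$ is $c_0+2a^2W^{\rm I}+b^2\overline{W^{\rm I}}-i\partial_tW^{\rm I}$. By \eqref{W1}, its Fourier coefficients, like those of $W^{\rm I}$, are $O(r\langle m\rangle^{-1}e^{-r|m|/4})$. Defining $U$ by Duhamel's formula from $t=+\infty$, we obtain $|Z_m|\lesssim\langle m\rangle^{-1}\min(r,\langle m\rangle^{-1})$. Thus
\[
\|Z\|\lesssim r,\qquad\|Z\|_{L^\infty}\lesssim r\Lambda,\qquad\|\partial_yZ\|\lesssim r^{1/2},
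\]
and $G=g+Z$ satisfies \eqref{hyp}. By \eqref{defect}, its defect is
\[
\cE=c_1rh+c_2(rh)^2+|G|^2G-|g|^2g-2a^2Z-b^2\bar Z .
\]
After expansion, every monomial containing $Z$ or $\bar Z$ contains another factor among $Z,\bar Z,rh,r\bar h$. Hence
\begin{equation}\label{Eexp}
\|\cE\|\lesssim r^{3/2}\Lambda,\qquad\|\partial_y\cE\|\lesssim r^{1/2}\Lambda .
\end{equation}

\medskip
\noindent\textbf{Step 2: the tangent directions.}
Along the path we have $X_0r=-\gamma pr$ and $\partial_\varphi|a+B|^2=\gamma$. By \eqref{X0}, modulo combinations of the $\zeta_j$ with coefficients $O(r^{1/2})$,
\begin{align*}
[X_0,\zeta_1]&=0,&[X_0,\zeta_3]&=\tfrac\gamma2\zeta_3+*\zeta_4+*\zeta_5+*\zeta_6,&[X_0,\zeta_5]&=\tfrac\gamma2\zeta_5+*\zeta_6,\\
[X_0,\zeta_2]&=-2a\zeta_1,&[X_0,\zeta_4]&=-\tfrac\gamma2\zeta_4+*\zeta_5+*\zeta_6,&[X_0,\zeta_6]&=-\tfrac\gamma2\zeta_6,
\end{align*}
where the stars are constants. The matrix $A$ defined by these relations has eigenvalues $0$ and $\pm\gamma/2$, so that $|e^{tA}|\lesssim e^{\gamma|t|}$.

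Let $Y_j=\zeta_j(g+W^{\rm I})$. By \eqref{W1}, $\zeta_jW^{\rm I}$ and its time derivative are $O_{L^2}(r^{1/2})$, and $K\zeta_jW^{\rm I}=-\zeta_jR$. Applying $\zeta_j$ to \eqref{eqg}, we see that the terms $\zeta_jR$ cancel and that
\[
\partial_tY_j+i\cL_tY_j=[X_0,\zeta_j]g+O_{L^2}(r^{1/2})=\sum_kA_{jk}Y_k+O_{L^2}(r^{1/2}).
\]
By \eqref{sympl} and \eqref{Pi}, for any solution of \eqref{lin} the vector $\ell=(\im\ip w{Y_j})_j$ satisfies
\begin{equation}\label{lexp}
|\ell'-A\ell|\lesssim r^{1/2}\|w\|+\|S\|,\qquad\|\Pi w\|\lesssim|\ell|+r^{1/2}\|w\| .
\end{equation}

\medskip
\noindent\textbf{Step 3: uniform estimates.}
Let $f^n\in C(\R,H^1)$ be the solution of \eqref{eqf} with $f^n(T_n)=G(T_n)$, and let $w=f^n-G$. Assume that, on $[T,T_n]$ with $T$ large,
\begin{equation}\label{bootexp}
\|w\|\le r^{5/4},\qquad\|\partial_yw\|\le r^{1/4}.
\end{equation}
Then $\|w\|_{L^\infty}\lesssim r^{3/4}$, and $r^{1/2}\|w\|+\|S\|\lesssim r^{4/3}$ by \eqref{source} and \eqref{Eexp}. We integrate \eqref{lexp}, then \eqref{drho}, then \eqref{dq}, from $T_n$. This gives successively
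\[
|\ell|+\|\Pi w\|\lesssim r^{4/3},\qquad|\rho(w)|\lesssim r^{4/3},\qquad\|w\|\lesssim r^{4/3}.
\]
The function $\partial_yw$ solves \eqref{lin} with a source whose $L^2$ norm is at most a constant times
\[
\|\partial_y\cE\|+\|\partial_yg\|_{L^\infty}\|w\|+\big(\|\partial_yZ\|+\|\partial_yw\|\big)\|w\|_{L^\infty}\lesssim r^{1/3}.
\]
Moreover $\|\Pi\partial_yw\|+|\rho(\partial_yw)|\lesssim r^{-1}\|w\|\lesssim r^{1/3}$. By \eqref{dq}, $\|\partial_yw\|\lesssim r^{1/3}$. These bounds improve \eqref{bootexp}. By continuity, they hold on $[T_*,T_n]$ for some $T_*$ independent of $n$.

\medskip
\noindent\textbf{Step 4: conclusion.}
As in \S\ref{s24}, a subsequence of $f^n$ converges in $H^{3/4}$, locally uniformly on $[T_*,\infty)$, to a solution $f$ of \eqref{eqf}. It satisfies $\|f-g\|_{H^1}\lesssim r^{1/3}$. By Theorem A, it extends to a solution in $C(\R,H^1)$. Its mass is $\lim_{t\to\infty}\|g\|^2=a^2$, and \eqref{Hsh} gives the asymptotics of its Sobolev norms. Theorem \ref{th2} is proved. \qed

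\appendix

\section{Inversion of the linearized operator}\label{appA}

\begin{proof}[Proof of Lemma \ref{lemL}]
\emph{Step 1: reduction to constant coefficients.} Let $E$ be the space of $H^{1/2}$ functions with mean zero, with the norm
\[
\|w\|_E^2=\sum_{m\ge1}(1+rm)|w_m|^2+m|w_{-m}|^2 .
\]
By \eqref{Tperp}, the map $\mathcal Uw=w_-+\Theta^2w_+$ sends $E$ onto $H^{1/2}\cap\cT^\perp$ and preserves the $L^2$ norm. We compute $\re\ip{L\mathcal Uw}{\mathcal Uw}$. Since $D\Theta=r|h|^2\Theta$,
\[
\ip{(K+2rD)\mathcal Uw}{\mathcal Uw}=\ip{(K+2rD)w}w+4\int|rh|^2|w_+|^2 .
\]
By \eqref{idh}, $|g_*|^2=8-2|rh|^2+O(r)$ uniformly. Also $\|rh\,w_-\|\le\|rh\|_{L^4}\|w_-\|_{L^4}\lesssim r^{1/4}\|w\|_E$. Hence
\[
2\int|g_*|^2|\mathcal Uw|^2=16\|w\|^2-4\int|rh|^2|w_+|^2+O(r^{1/4}\|w\|_E^2),
\]
and the two integrals containing $|rh|^2$ cancel. Next, $g_*^2\in\cT$ is orthogonal to $w_-^2$ and to $(\Theta^2w_+)^2$, and $|g_*^2\overline\Theta^2-8|\lesssim r+|rh|$. Therefore
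\[
\re\int g_*^2\,\overline{\mathcal Uw}^2=16\re\int w_+w_-+O(r^{1/4}\|w\|_E^2).
\]
Altogether, up to $O(r^{1/4}\|w\|_E^2)$, the form $\re\ip{L\mathcal Uw}{\mathcal Uw}$ is equal to
\[
\sum_{m\ge1}(6+2rm)|w_m|^2+(8+2m-2rm)|w_{-m}|^2+16\re(w_mw_{-m}).
\]
For $m\ge2$ and $r\le\frac18$, the product of the diagonal coefficients is at least $69>64$. These blocks are thus uniformly coercive for the norm of $E$. The block $m=1$ is given by a $2\times2$ matrix of determinant $-4+O(r)$. So, for small $r$, the symmetric form $\re\ip{L\mathcal Uw}{\mathcal U\tilde w}$ is represented on $E$ by an operator with uniformly bounded inverse.

\emph{Step 2: solution in $L^2$.} By Step 1, for $\Phi\in L^2$ there is a unique $W\in H^{1/2}\cap\cT^\perp$ such that $\tau=LW-\Phi$ belongs to $\cT$, and $\|W\|\lesssim\|\Phi\|$. Since $L$ is symmetric and $\|Le\|\lesssim\|e\|$ for $e\in\cT$, we also have $\|\tau\|\lesssim\|\Phi\|$. The same bound on $Le$ allows us to prescribe $\Pi W$. Thus the system
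\begin{equation}\label{bord}
LW-\sum_{j=0}^2\tau_je_j=\Phi,\qquad\ip W{e_j}=d_j\quad(j=0,1,2)
\end{equation}
has a unique solution, and $\|W\|+\sum|\tau_j|\lesssim\|\Phi\|+\sum|d_j|$ uniformly in $r$.

\emph{Step 3: derivatives.} For fixed $r$, the operator $K+2rD$ is elliptic of order one. So \eqref{bord} defines an isomorphism from $H^{k+1}\times\C^3$ to $H^k\times\C^3$, which depends smoothly on $r$. The solution is therefore smooth in $(\mu,y)$ when the data are.

We take $d=0$ and apply $(r\partial_y)^kV_1\cdots V_l$ to \eqref{bord}. For the constraints we integrate by parts in $y$ and use $e_j\in S^0_\flat$. We obtain a system of the same form for the derivative of $W$. The commutators of $L$ with $r\partial_y$ are bounded on $L^2$. Its derivatives with respect to $r\partial_r$ are sums of $2rD$ and of bounded operators. Thus the new data involve only derivatives of $\Phi$, and derivatives of the solution with smaller $l$, or with the same $l$ and smaller $k$. By induction on $l$, and on $k$ for fixed $l$, we get $W,\tau\in S^m$. The equation then gives $KW\in S^m$. The proof for $S^1_\flat$ is identical.
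\end{proof}

\section{Computation of the conserved quantities}\label{appB}

\begin{proof}[Proof of Lemma \ref{lemI}]
The function $W\in S^1$ is orthogonal to $\cT$, which contains $g$ and $Dg$. Hence
\[
I_1=a^2+r\beta^2+\|W\|^2,\qquad I_2=\beta^2+r^{-1}\ip{rDW}W,
\]
which proves the first two claims.

From \eqref{idh}, $\int h=\int h^2=0$ and $\int h|h|^2=p/r^2$, we get
\[
\int|g|^4=a^4+r\beta^2\big(4a^2+4ap\re B+(1+p^2)\beta^2\big).
\]
Since $\ip{(K-2)g}g=-2r\beta^2$ and $\|g\|^2=a^2+r\beta^2$, it follows that, modulo $s^2$,
\[
H(g)=\tfrac12(a^2-8)^2+r\beta^2\big(|a+B|^2+a^2-10\big).
\]

By \eqref{eqg}, $(K-10)g+|g|^2g-R\in\cT$. So the part of $H(g+W)$ which is linear in $W$ is $2\re\ip RW=-2\re\ip{KW^{\rm I}}W$. The terms of higher degree are in $s^2$, except $\ip{KW}W$. Thus, modulo $s^2$,
\[
I_3-H(g)=\ip{KW}W-2\re\ip{KW^{\rm I}}W=\ip{KW^{\rm II}}{W^{\rm II}}-\ip{KW^{\rm I}}{W^{\rm I}} .
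\]
The first term on the right is in $s^2$ by Proposition \ref{propF}. By \eqref{W1},
\[
\ip{KW^{\rm I}}{W^{\rm I}}=r^2\beta^2|a+pB|^4\sum_{n\ge1}\frac{p^{2n-2}}{2n+2}=r^2\beta^2|a+pB|^4\,\frac{\Lambda-p^2}{2p^4},
\]
which equals $\frac12\beta^2|a+B|^4r^2\Lambda$ modulo $s^2$.
\end{proof}

\end{document}
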